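\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tet}{Tet}

\begin{document}

\title{The tails of an arbitrary quantum spin network}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every quantum spin network whose colors are linear in $n$, planar or knotted, adequate or not, has a tail to all orders in the following sense. On each residue class of $n$ modulo some $D$, its normalized evaluation has an asymptotic expansion in powers of $q^{n/D}$, whose coefficients are $q$-series depending polynomially on $n$. The same holds for the colored Jones polynomial of every knot and every simple Lie algebra. This proves the stability conjecture of Garoufalidis and Vuong with $q^n$ replaced by $q^{n/D}$, and we show that the conjecture is false without this change. The main step is to show that every $q$-hypergeometric multisum satisfies a recurrence with quasi-unipotent monodromy. We also give planar networks colored by $n$ and $2n$ whose tails run through the theta functions of all the Andrews--Gordon identities of a given modulus.
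\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The lowest coefficients of the colored Jones polynomial of an alternating link stabilize as the color grows. Dasbach and Lin \cite{DL} proved this for the first three coefficients and conjectured it for all of them. The limiting $q$-series, the tail \cite{AD}, was shown to exist by Armond \cite{Ar} for adequate links. Garoufalidis and L\^e \cite{GL2} proved stability to all orders for alternating links.

In \cite{Ha} Hajij studied tails of planar quantum spin networks with edges colored $n$ or $2n$. He found local relations and product formulas for them, and derived Andrews--Gordon identities for the theta and false theta functions. His relations are stated for adequate closures, and his product formulas assume that the tails exist. He gave some inadequate networks with a tail and left open which closures have one \cite[Remark 4.3]{Ha}. The later existence theorem of Elhamdadi, Hajij and Levitt \cite{EHL} also assumes adequacy.

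Without adequacy the lowest terms of a state sum may cancel, and much less is known. Garoufalidis \cite{Ga1} proved that the degree of a $q$-holonomic sequence is eventually a quasi-polynomial and that its lowest coefficients satisfy linear recurrences. This allows exponential growth. Garoufalidis and Vuong \cite{GV} conjectured that, for every knot and simple Lie algebra, the normalized colored Jones polynomial has an expansion in powers of $q^n$ with quasi-polynomial coefficients. They proved this for torus knots in rank two. Yuasa \cite{Yu} obtained tails for adequate links and one-row colors of $\mathfrak{sl}_3$. Lee and van der Veen \cite{LV} found knots whose leading coefficient grows linearly in $n$.

In this paper we remove the hypotheses of adequacy and planarity, and the restriction to the colors $n$ and $2n$. Let $F(n)$ be the evaluation of any quantum spin network in $S^3$ with colors linear in $n$, and let $\widehat F(n)$ be $F(n)$ divided by its lowest power of $q$. Our main result, Theorem \ref{main}, gives an integer $D$ such that on each residue class modulo $D$ either $F(n)$ is eventually zero or, for every $J$,
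\[
\widehat F(n)=\sum_{j<J}\Phi_j(n,q)\,q^{j\lfloor n/D\rfloor}+O(q^{Jn/D}),
\qquad \Phi_j\in\Q((q))[n].
\]
Theorem \ref{jones} gives the same expansion for all knots and all simple Lie algebras. This is the conjecture of \cite{GV}, except that fractional powers of $q^n$ are allowed. They have to be allowed: a cable of the $(-2,3,7)$ pretzel knot contradicts the conjecture as originally stated (Proposition \ref{counter}). The dependence on the residue class is necessary already for planar networks colored by $n$ and $2n$ (Proposition \ref{prism}), and the polynomial dependence on $n$ is necessary by \cite{LV}. These are existence theorems; we do not give a general formula for $D$ or $\Phi_j$.

We deal with cancellation through recurrences. Theorem \ref{qu} shows that a $q$-hypergeometric multisum satisfies a recurrence in which every root of every edge polynomial is a root of unity times a rational power of $q$. Garoufalidis, Radchenko and Wheeler \cite[Section 2]{GRW} call this property quasi-unipotent monodromy and record the conjecture that it holds throughout quantum topology. We obtain it for spin networks and colored Jones polynomials.

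The proof specializes $q$ to roots of unity. Its model is Katz's proof of the monodromy theorem by $p$-curvature \cite{Ka}, which Di Vizio and Hardouin \cite{DH} adapted to $q$-difference equations with nilpotent reduction. We have no nilpotence to work with. We use instead that the support of the relevant module at a root of unity, as studied for instance by Etingof \cite{Et}, lies in a variety that does not depend on the root.

\subsection{Plan of the paper}
Section \ref{s2} collects the background. Section \ref{s3} proves quasi-unipotence, and Section \ref{s4} deduces the existence of tails. Section \ref{s5} extends Hajij's relations to arbitrary closures and computes the tails of some inadequate networks. Section \ref{s6} treats the colored Jones polynomial.

\section{Background}\label{s2}

\subsection{Number theory}
Let $\N=\{0,1,2,\dots\}$. We write $\ord$ for the lowest exponent of $q$ in a Puiseux series, with $\ord 0=\infty$. The notation $g(n)=O(q^{cn})$ means that $\ord g(n)-cn$ is bounded below. As usual $(a;q)_n=\prod_{j=0}^{n-1}(1-aq^j)$. The theta and false theta functions are
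\[
f(a,b)=\sum_{i\in\Z}a^{i(i+1)/2}b^{i(i-1)/2},\qquad
\Psi(a,b)=\Big(\sum_{i\ge0}-\sum_{i<0}\Big)a^{i(i+1)/2}b^{i(i-1)/2}.
\]
For $\ell\ge0$, Euler's identities give
\begin{equation}\label{euler}
(q;q)_\ell=(q;q)_\infty\sum_{k\ge0}\frac{q^{k(\ell+1)}}{(q;q)_k},\qquad
\frac1{(q;q)_\ell}=\frac1{(q;q)_\infty}\sum_{k\ge0}\frac{(-1)^kq^{k(k+1)/2+k\ell}}{(q;q)_k}.
\end{equation}

\begin{definition}
A \emph{multisum} is a finite sum of sequences of the form
\begin{equation}\label{multisum}
F(n)=\sum_{k\in\Z^p:\ (n,k)\in\Pi}(-1)^{\lambda(n,k)}q^{Q(n,k)}
\prod_{j}(q^{d_j};q^{d_j})_{\ell_j(n,k)}^{\varepsilon_j}.
\end{equation}
Here $\Pi\subset\{n\ge0\}$ is a rational polyhedron with finitely many lattice points for each $n$, and $Q$ is a rational polynomial of degree at most two. The functions $\lambda,\ell_j$ are affine with integer coefficients, and $\ell_j\ge0$ on $\Pi$. The product is finite, the $d_j$ are positive integers and $\varepsilon_j=\pm1$.
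\end{definition}

If $F$ is a multisum, so is $n\mapsto F(Dn+\rho)$.

Define operators on sequences by $xF(n)=q^nF(n)$ and $yF(n)=F(n+1)$, so that $yx=qxy$. Let $P=\sum p_{ij}x^iy^j$ be a nonzero finite sum with $p_{ij}\in\CC[q^{\pm1/r}]$. Let $s=a/b$ in lowest terms, with $b>0$. Give $x$ weight $1$ and $y$ weight $s$. The terms of $P$ of least weight add up to
\begin{equation}\label{edge}
x^{i_0}y^{j_0}E(x^{-a}y^b)
\end{equation}
for a polynomial $E$ with $E(0)\neq0$, called a \emph{lower edge polynomial} of $P$. The finitely many $s$ for which $E$ is not constant are the \emph{slopes} of $P$. The terms of greatest weight define the upper edge polynomials in the same way.

\begin{definition}
The operator $P$ is \emph{quasi-unipotent} if every root of each of its edge polynomials has the form $\omega q^c$, with $\omega$ a root of unity and $c\in\Q$.
\end{definition}

\subsection{Skein theory}
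We use the Kauffman bracket with $q=A^4$, and refer to \cite{KL,MV} for the facts below. A \emph{quantum spin network} is a trivalent graph $\Gamma\subset S^3$, given by a diagram with the blackboard framing, together with a coloring $\gamma$ of its edges by $\N$. Circle components are allowed. Its evaluation $\langle\Gamma,\gamma\rangle\in\Q(A)$ is obtained by placing Jones--Wenzl projectors on the edges. It is zero unless the coloring is admissible, that is, unless the colors at each vertex have an even sum and satisfy the triangle inequalities. The quantum factorial is
\begin{equation}\label{fact}
[k]!=q^{-k(k-1)/4}(1-q)^{-k}(q;q)_k .
\end{equation}
The circle, the theta graph and the tetrahedron evaluate to
\begin{gather}
\Delta_a=(-1)^a\frac{[a+1]!}{[a]!},\qquad
\Theta(a,b,c)=(-1)^{h}\frac{[h+1]!\,[h-a]!\,[h-b]!\,[h-c]!}{[a]!\,[b]!\,[c]!},\label{theta}\\
\Tet=\frac{\prod_{i,j}[b_j-a_i]!}{\prod_e[c_e]!}\sum_{\max a_i\le k\le\min b_j}
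\frac{(-1)^k[k+1]!}{\prod_i[k-a_i]!\prod_j[b_j-k]!}.\label{tet}
\end{gather}
Here $h=(a+b+c)/2$, the $c_e$ are the six colors of the tetrahedron, the $a_i$ are their half-sums at the four vertices, and the $b_j$ are their half-sums along the three $4$-cycles.

\begin{lemma}\label{skein}
For all colorings $\gamma,\gamma'$ of $\Gamma$, the sequence $\langle\Gamma,n\gamma+\gamma'\rangle$ is a multisum. Each of its terms lies in $A^e\Z((q))$ for some integer $e$.
\end{lemma}

\begin{proof}
We use the recoupling algorithm. Fuse the two strands $a,b$ at each crossing into an edge $c$, and remove the crossing at the cost of
$(-1)^{(a+b-c)/2}A^{\pm(a(a+2)+b(b+2)-c(c+2))/2}$.
Reduce the resulting planar graph to circles by erasing bridges, which must have color zero, shortening faces by recoupling, and removing bigons. The sequence of moves depends only on the diagram. The result is a finite sum over the colors of the new edges, subject to admissibility and linear equations, of a product of twist coefficients and factors $\Delta^{\pm1}$, $\Theta^{\pm1}$ and $\Tet$.

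Adjoin all the half-sums as summation variables. Then the parity conditions become linear equations, and all signs and arguments of factorials are integral affine functions. In each of \eqref{theta} and \eqref{tet} the arguments of the factorials in the numerator add up to one more than those in the denominator. For \eqref{tet} this follows from $\sum a_i=\sum b_j=\sum c_e$. So \eqref{fact} contributes only a fixed power of $1-q=(q;q)_1$, and the sum has the form \eqref{multisum}.

For the second claim, smooth all crossings and expand each projector by Wenzl's recursion. A word in $l$ cup-cap generators has its coefficient in $A^{2l}\Z((q))$. Switching a smoothing, or replacing a generator by the identity, changes the number of circles by one, and a circle has value $-A^{-2}(1+q)$. Hence all terms of the expansion lie in the same set $A^e\Z((q))$.
\end{proof}

\section{The recurrence of a multisum}\label{s3}

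\begin{theorem}\label{qu}
Every multisum is annihilated by a nonzero quasi-unipotent operator.
\end{theorem}

As in the method of Wilf and Zeilberger \cite{WZ}, we find a recurrence for the summand whose coefficients do not involve the summation variables, and then sum it. The new point is to control this recurrence at roots of unity. Fix a multisum $F$, extended by zero to $n<0$.

\subsection{A normal form}
Let $t=q^{1/r}$. Call a function $G\colon\Z\times\Z^N\to\CC((t))$ \emph{decaying} if, for each $n$, $\ord G(n,k)\to\infty$ as $|k|\to\infty$.

\begin{lemma}\label{normal}
For suitable $r$ and $N$ we have $F(n)=\sum_{k\in\Z^N}\sum_\iota c_\iota G_\iota(n,k)$, with finitely many constants $c_\iota\in\CC((t))$ and decaying functions $G_\iota$ of the form
\begin{equation}\label{G}
G(n,k)=\delta_{n,\,\nu\cdot k+\nu_0}\,(-1)^{\lambda\cdot k}\,t^{Q(k)}\prod_{i=1}^N\varphi_i(k_i).
\end{equation}
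Here $\nu,\lambda\in\Z^N$, $\nu_0\in\Z$, and $Q\in\Z[k]$ has degree at most two. Each $\varphi_i$ vanishes on the negative integers. On $\N$ it is either $1$ (first type) or $1/(t^{\kappa_i};t^{\kappa_i})_{k_i}$ with $\kappa_i$ a positive integer (second type).
\end{lemma}

\begin{proof}
The lattice points of $\Pi$ form a finite disjoint union of sets $a+\N b_1+\dots+\N b_l$ with linearly independent $b_i$. To see this standard fact, triangulate the closed cone over $\Pi\times\{1\}$, which is pointed if $\Pi$ has a lattice point. The lattice points of a relatively open simplicial cone are a finite disjoint union of translates of the free monoid on its generators. Now take the points of height one.

Parametrize each of these sets by $\N^l$. This gives the variables of the first type. Expand every Pochhammer symbol by \eqref{euler}. This gives the variables of the second type. For fixed $n$ the former take finitely many values and the series \eqref{euler} converge, so the summand is decaying. To have the same $N$ for all pieces, insert factors $1/(q;q)_0$ before expanding. Finally choose $r$ to clear the denominators in the exponents.
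\end{proof}

\subsection{Reduction at roots of unity}
Let $w_i$ be multiplication by $t^{k_i}$ and let $z_i$ be the shift $k_i\mapsto k_i+1$. Let $\mathcal T$ be the quantum torus over $\CC[t^{\pm1}]$ generated by $x,y,w_i,z_i$ and their inverses. Thus $yx=t^rxy$, $z_iw_i=tw_iz_i$, and all other pairs of generators commute. Put
\[
M=\bigoplus_\iota\mathcal TG_\iota,\qquad e=(G_\iota)_\iota\in M,\qquad
R=\CC[t^{\pm1},x^{\pm1},z_1^{\pm1},\dots,z_N^{\pm1}].
\]
The letter $\zeta$ denotes a root of unity of odd prime order $m$, and ``almost all $\zeta$'' means all but finitely many of these. Let $M_\zeta=M/(t-\zeta)M$. The elements
\[
X=x^m,\qquad Y=y^m,\qquad W_i=w_i^m,\qquad Z_i=z_i^m
\]
are central in $\mathcal T/(t-\zeta)$. They make every $M_\zeta$ a finitely generated module over one Laurent polynomial ring $\mathcal Z$ in $2N+2$ variables.

\begin{lemma}\label{support}
There is an ideal $I\subset\mathcal Z$, independent of $\zeta$, such that $\dim\mathcal Z/I\le N+1$ and $IM_\zeta=0$ for almost all $\zeta$.
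\end{lemma}

\begin{proof}
By intersecting ideals we may assume $M=\mathcal TG$, with $G$ as in \eqref{G}. Put $\kappa_i=1$ for the variables of the first type, and let
\[
v_i=y^{-\nu_i}z_i^{-1},\qquad \pi_i=\prod_{a=0}^{m-1}(1-t^{-a\kappa_i}w_i^{\kappa_i}).
\]
The function $\pi_i$ vanishes for $0\le k_i<m$. The shift $v_i^m$ preserves the delta function in \eqref{G}. It multiplies $(-1)^{\lambda\cdot k}t^{Q(k)}$ by
$\mu_i=(-1)^{\lambda_i}t^{mc}\prod_jw_j^{-mh_{ij}}$,
where $(h_{ij})$ is the Hessian of $Q$ and $c$ is an integer. So on all of $\Z\times\Z^N$ we have
\[
\pi_i(v_i^m-\mu_i)G=0\quad\text{(first type)},\qquad
(v_i^m-\mu_i\pi_i)G=0\quad\text{(second type)}.
\]
Also $x^mG=t^{mr\nu_0}\prod_jw_j^{mr\nu_j}G$.

Set $t=\zeta$, where $m$ divides no $\kappa_i$. Then $\pi_i$ becomes $1-W_i^{\kappa_i}$, and $\mu_i$ becomes $\bar\mu_i=(-1)^{\lambda_i}\prod_jW_j^{-h_{ij}}$. Hence the class of $G$ is killed by $X-\prod_jW_j^{r\nu_j}$ and, according to the type of $i$, by
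\[
(1-W_i)(Y^{-\nu_i}Z_i^{-1}-\bar\mu_i)\qquad\text{or}\qquad
Y^{-\nu_i}Z_i^{-1}-\bar\mu_i(1-W_i^{\kappa_i}).
\]
These elements are central, so they kill $M_\zeta$. They do not depend on $\zeta$. On their common zero set $X$ is determined by the $W_j$, and for each $i$ either $W_i=1$ or $Z_i$ is determined by $Y$ and the $W_j$. So this set has dimension at most $N+1$.
\end{proof}

Let $R_\zeta$ be the localization of $R$ at the prime $(t-\zeta)$. Its residue field is $\CC(x,z)$. The next proof is a version of P.~Hall's generic freeness argument \cite{Hall}.

\begin{lemma}\label{free}
There is a finite subset of $M$ that is a basis of $R_\zeta\otimes_RM$ over $R_\zeta$ for almost all $\zeta$.
\end{lemma}

\begin{proof}
Again assume $M=\mathcal TG$. List $y^{\pm1},w_1^{\pm1},\dots,w_N^{\pm1}$ as $\eta_1,\dots,\eta_{2N+2}$. They commute, and conjugation by each is an automorphism of $R$ fixing $t$. So $M=\sum_\alpha R\eta^\alpha G$, with $\alpha\in\N^{2N+2}$. Order the $\alpha$ lexicographically. Let $\mathcal S$ be the set of $\alpha$ for which
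\[
g\,\eta^\alpha G\in\sum_{\beta<\alpha}R\,\eta^\beta G\quad\text{for some nonzero }g\in R.
\]
The $\eta^\alpha G$ with $\alpha\notin\mathcal S$ are linearly independent over $R$. By Dickson's lemma, $\mathcal S$ has finitely many minimal elements $\alpha_j$ for the componentwise order. Choose a relation for each, with coefficient $g_j$. For almost all $\zeta$, no $g_j$ is divisible by $t-\zeta$. Multiplying the relation for $\alpha_j$ on the left by $\eta^\beta$ gives one for $\alpha_j+\beta$. Its coefficient is a conjugate of $g_j$, hence a unit of $R_\zeta$. By induction along the well-ordering, the $\eta^\alpha G$ with $\alpha\notin\mathcal S$ form a basis of $R_\zeta\otimes_RM$.

To see that this basis is finite, reduce modulo $t-\zeta$. We obtain a basis over $\CC(x,z)$ of
\[
V_\zeta=\CC(x,z)\otimes_{\CC[x^{\pm1},z^{\pm1}]}M_\zeta
=\CC(X,Z)\otimes_{\CC[X^{\pm1},Z^{\pm1}]}M_\zeta .
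\]
By Lemma \ref{support}, any $N+2$ elements of $\mathcal Z/I$ satisfy a nonzero polynomial relation. So the finitely generated algebra $\CC(X,Z)\otimes\mathcal Z/I$ is algebraic, hence finite dimensional, over $\CC(X,Z)$. The space $V_\zeta$ is a finitely generated module over it.
\end{proof}

For an operator $P$, write $P_\zeta$ for its specialization at $t=\zeta$. Let $B_\zeta$ be the subring of $\mathcal T/(t-\zeta)$ of polynomials in $y$ with coefficients in $\CC[x^{\pm1},z^{\pm1}]$. The $z_i$ are central in $B_\zeta$.

\begin{lemma}\label{kfree}
There are a nonzero $P=\sum_{j=0}^dp_jy^j$, with $p_j\in R$ and $Pe=0$, and a nonzero $H\in\CC[X,Y,Z]$ with the following property. For almost all $\zeta$,
\[
g\,H(x^m,y^m,z^m)=S\,P_\zeta
\]
for some $S\in B_\zeta$ and some nonzero $g\in\CC[x^{\pm1},z^{\pm1}]$.
\end{lemma}

\begin{proof}
By Lemma \ref{support}, $I$ contains a nonzero polynomial $H$ in the $N+2$ variables $X,Y,Z_i$. By Lemma \ref{free}, $M$ has finite rank over $R$. Let $d$ be least such that $e,ye,\dots,y^de$ are dependent over $R$, and let $Pe=0$ be a relation. Then $p_d\ne0$.

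The coordinate matrix of $e,\dots,y^{d-1}e$ in the basis of Lemma \ref{free} has a nonzero $d\times d$ minor. For almost all $\zeta$, this minor and $p_d$ are units of $R_\zeta$. Then $P_\zeta$ has order $d$, and $e,\dots,y^{d-1}e$ remain independent in $V_\zeta$. Divide $H(x^m,y^m,z^m)$ on the right by $P_\zeta$ in the skew polynomial ring over $\CC(x,z)$. The remainder has order less than $d$ and kills the image of $e$ in $V_\zeta$, so it is zero. Now clear denominators.
\end{proof}

\subsection{Summing the recurrence}
The ring $B_\zeta$ is a free left module over the commutative ring $\CC[x^{\pm1},z^{\pm1},Y]$, with basis $1,y,\dots,y^{m-1}$. Let $\Nm(S)$ be the determinant of right multiplication by $S$. It is multiplicative and commutes with specializing the $z_i$. We need three more properties.
\begin{enumerate}
\item[(N1)] We have $\Nm(y)=Y$ and $\Nm(g(x,z))=\prod_{j=0}^{m-1}g(\zeta^{rj}x,z)$. A polynomial $H$ in $X,Y,z$ has norm $H^m$.
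\item[(N2)] If $b>0$ is prime to $m$ and $c\in\CC$, then $\Nm(x^{-a}y^b-c)=x^{-am}Y^b-c^m$. Indeed, the matrix of $x^{-a}y^b$ is a weighted $m$-cycle, and $(x^{-a}y^b)^m=x^{-am}Y^b$ because $m$ is odd.
\item[(N3)] Give $x$ and $y$ arbitrary weights, and let $S_0$ be the part of $S$ of least weight. If $\Nm(S_0)\ne0$, it is the part of $\Nm(S)$ of least weight. Indeed, the $(j,j')$ entry of the matrix of a monomial has the weight of that monomial plus $j-j'$ times the weight of $y$. These corrections cancel in every term of the determinant.
\end{enumerate}
Applying (N1) and (N3) to the term of highest degree in $y$ shows that $\Nm(S)\neq0$ whenever $S\ne0$.

Call a nonzero operator $P$ in $t,x,y,z_1,\dots,z_l$ \emph{controlled} if there is a nonzero $H\in\CC[X,Y,Z_1,\dots,Z_l]$ such that, for almost all $\zeta$,
\begin{equation}\label{control}
\Nm(P_\zeta)\ \text{ divides }\ g_\zeta(x,z)\,H(x^m,Y,z^m)^m
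\end{equation}
for some nonzero Laurent polynomial $g_\zeta$.

\begin{lemma}\label{sum}
The sequence $F$ is annihilated by a controlled operator that involves no $z_i$.
\end{lemma}

\begin{proof}
Taking norms in Lemma \ref{kfree} shows that the operator $P$ found there is controlled. It annihilates the decaying function $G=\sum c_\iota G_\iota$. We remove the variables one at a time.

Write $P=(z_N-1)^aP'$, where $P''=P'|_{z_N=1}$ is nonzero. The function $P'G$ is decaying, and $z_N-1$ is injective on decaying functions. So $P'G=0$. Summing over $k_N$ shows that $P''$ annihilates the decaying function $\sum_{k_N}G$.

We check that $P''$ is controlled. The divisibility \eqref{control} holds for $P'$. Move all factors $Z_N-1$ from $H$ into $g_\zeta$. For almost all $\zeta$ we have $\Nm(P''_\zeta)\ne0$, so the prime $z_N-1$ does not divide $\Nm(P'_\zeta)$. We may therefore delete all factors $z_N-1$ from $g_\zeta$. Now set $z_N=1$. Both $H$ and $g_\zeta$ stay nonzero, and we obtain \eqref{control} for $P''$. Repeating this $N$ times proves the lemma.
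\end{proof}

\subsection{The edge polynomials}
The next lemma is a variant of the theorem of Ihara, Serre and Tate on torsion points of plane curves \cite{La}. We give a direct proof.

\begin{lemma}\label{torsion}
Let $E(t,u)\in\CC[t^{\pm1},u]$ satisfy $E(t,0)\ne0$, and let $\Sigma\subset\CC^\times$ be finite. Suppose that, for almost all $\zeta$, every root $c$ of $E(\zeta,u)$ satisfies $c^m\in\Sigma$. Then every root of $E$, as a polynomial in $u$, is a root of unity times a rational power of $t$.
\end{lemma}

\begin{proof}
We may assume that $E$ is irreducible and of positive degree in $u$. On some open interval $U\subset(0,1)$ there is an analytic function $h\colon U\to\CC$ with $E(e^{2\pi i\theta},e^{2\pi ih(\theta)})=0$. For large primes $m$ and $j/m\in U$ we have $e^{2\pi imh(j/m)}\in\Sigma$.

Fix $\theta\in U$, choose $j=j(m)$ with $j/m\to\theta$, and put
\[
\delta_m=h\Big(\frac{j+1}m\Big)-2h\Big(\frac jm\Big)+h\Big(\frac{j-1}m\Big).
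\]
Then $m\delta_m\to0$, while $e^{2\pi im\delta_m}$ stays in a fixed finite set. Hence $\delta_m=0$ for large $m$, and $h''(\theta)=\lim m^2\delta_m=0$.

So $h(\theta)=\alpha\theta+\beta$, and $e^{2\pi i(\alpha j+\beta m)}\in\Sigma$. For one large $m$, two values of $j$ give the same element of $\Sigma$, so $\alpha\in\Q$. Two different primes also give the same element, so $\beta\in\Q$. If $L$ is a common denominator, then $E$ has infinitely many zeros in common with $u^L-t^{L\alpha}$, and therefore divides it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{qu}]
Let $P$ be the operator of Lemma \ref{sum}, with its polynomial $H(X,Y)$. Fix $s=a/b$, and let $E(t,u)$ be the lower edge polynomial in \eqref{edge}. Give $X$ and $Y$ weights in the ratio $1:s$. The part of $H$ of least weight is a monomial times $E_H(X^{-a}Y^b)$, for a nonzero $E_H\in\CC[u]$ that does not depend on $\zeta$.

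For almost all $\zeta$, no nonzero coefficient of $P$ vanishes at $\zeta$, and $m\nmid b$. Factor $E(\zeta,u)$ into linear factors, and let $c$ be a root. Then $c\neq0$. By (N1)--(N3), $x^{-am}Y^b-c^m$ divides the part of least weight of $\Nm(P_\zeta)$. The part of least weight of $g_\zeta(x)$ is a monomial. So \eqref{control} shows that $x^{-am}Y^b-c^m$ divides a monomial times $E_H(x^{-am}Y^b)^m$. Hence $E_H(c^m)=0$.

Now apply Lemma \ref{torsion}, with $\Sigma$ the set of nonzero roots of $E_H$. For the upper edge polynomials, reverse the signs of the weights.
\end{proof}

\begin{remark}\label{minimal}
If $F$ takes values in $\Q(q)$, its recurrence $P_0$ of least order over $\Q[q,x]$ is also quasi-unipotent. Indeed, expand the coefficients of $P$ in a basis of $\CC(t)$ over $\Q(q)$. Each component annihilates $F$, so $g(x)P=SP_0$ for some $S$ and some $g\neq0$. Parts of extreme weight multiply, so each edge polynomial of $P_0$ divides one of $P$. The same argument works over $\Q(A)$.
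\end{remark}

\section{Existence of the tails of a quantum spin network}\label{s4}

For a nonzero series $F$, put $\widehat F=q^{-\ord F}F$.

\begin{definition}\label{complete}
A sequence $F(n)$ has a \emph{complete tail} if there is $D\ge1$ such that on each residue class modulo $D$ one of the following holds.
\begin{enumerate}
\item $F(n)=0$ for all large $n$.
\item $F(n)\neq0$ for all large $n$, and there are $\Phi_j\in\Q((q))[n]$, $j\geq0$, with values in $\Z((q))$ on that class, such that for every $J$
\[
\widehat F(n)=\sum_{j<J}\Phi_j(n,q)\,q^{j\lfloor n/D\rfloor}+O(q^{Jn/D}).
\]
\end{enumerate}
The \emph{tail} on that class is $0$ in the first case and $\Phi_0$ in the second.
\end{definition}

In particular, each coefficient of $\widehat F(n)$ is eventually a quasi-polynomial in $n$, with period and degree bounded independently of the coefficient. If a tail in the sense of \cite{Ha} exists, it equals $\pm\Phi_0$ on every class.

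\begin{theorem}\label{main}
Let $\Gamma\subset S^3$ be any framed trivalent graph and let $\gamma,\gamma'$ be any colorings. Then the sequence $\langle\Gamma,n\gamma+\gamma'\rangle$ has a complete tail. More generally, so does every multisum $F$ such that each $F(n)$ lies in $q^{e_n}\Z((q))$ for some $e_n\in\Q$.
\end{theorem}

We first expand the solutions of a quasi-unipotent recurrence. Expansions of this shape appear in \cite{Ga1}. We need an asymptotic version whose leading term is nonzero, and we prove it directly.

\begin{proposition}\label{expand}
Let $F\colon\N\to\CC((q^{1/r}))$ be annihilated by a quasi-unipotent operator $P$, and suppose that $F$ is not eventually zero. Then there are a root $t$ of $q$, integers $s,a_0,D$, and quasi-polynomials $\psi_a(n)$ of period $D$ with coefficients in $\CC((t))$, not all zero, such that for every $J$
\begin{equation}\label{expansion}
t^{-sn(n-1)/2}F(n)=\sum_{a_0\le a<J}\psi_a(n)\,t^{an}+O(t^{Jn}).
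\end{equation}
\end{proposition}

\begin{proof}
Put $t=q^{1/r}$ and rewrite $P$ in terms of $\xi=t^n$. This multiplies the slopes by $r$. Once they are integers, an edge polynomial $E(u)$ is replaced, up to a constant factor, by $E(q^cu^b)$, with $c\in\Q$ independent of $r$. So after enlarging $r$ we may assume that all slopes are integers, and that all roots of the lower edge polynomials have the form $\omega t^a$ with $a\in\Z$ and $\omega^D=1$. In this proof orders are taken in $t$.

For $s\in\Z$ let $g_s(n)=t^{-sn(n-1)/2}F(n)$. This sequence is annihilated by the operator obtained from $P$ by the substitution $y\mapsto\xi^sy$. Up to a monomial in $t$ and $\xi$, that operator is
\[
P_s=y^{j_1}E_s(y)+\xi P_s',
\]
where $E_s$ is the lower edge polynomial for $s$ and $P'_s$ is polynomial in $\xi$. Call a sequence \emph{moderate} if it is $O(t^{Jn})$ for some $J\in\Z$, and \emph{negligible} if this holds for every $J$.

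\emph{Step 1. If $g_s$ is moderate, it has an expansion \eqref{expansion}, possibly zero.}
Let $\mathcal E$ be the $\CC((t))$-span of the sequences $n^i(\omega t^a)^n$, with $i\in\N$, $a\in\Z$ and $\omega^D=1$. Put $\mathcal E_J=\mathcal E+O(t^{Jn})$. We claim that if $c=\omega t^a$ and $(y-c)g\in\mathcal E_J$, then $g\in\mathcal E_J$. Since $y-c$ maps $\mathcal E$ onto itself, we may assume that $b=(y-c)g$ is $O(t^{Jn})$. Up to a multiple of $c^n$, the sequence $g(n)$ then equals
\[
\sum_{0\le k<n}c^{n-1-k}b(k)\quad\text{if }a\ge J,\qquad
-\sum_{k\ge n}c^{n-1-k}b(k)\quad\text{if }a<J.
\]
In either case the sum is $O(t^{Jn})$, which proves the claim.

If $g_s\in\mathcal E_J$, the recurrence gives $E_s(y)g_s\in\mathcal E_{J+1}$. Applying the claim to each linear factor of $E_s$ gives $g_s\in\mathcal E_{J+1}$. So $g_s$ lies in every $\mathcal E_J$. An element of $\mathcal E$ that is $O(t^{Jn})$ has no term with $a<J$, so these approximations fit together into one expansion. It is zero exactly when $g_s$ is negligible.

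\emph{Step 2. If $g_s$ is negligible, then $g_{s+1}$ is moderate and $P$ has a slope greater than $s$.}
Let $i_j$ be the order in $\xi$ of the coefficient of $y^j$ in $P_s$. As $P_s$ has no slope in $(0,1)$, one index $j_0$ minimizes $i_j+\sigma j$ for all $\sigma\in[0,1]$. Solve the recurrence for that term. For large $n$ we get
\[
g_s(n)=\sum_{j\ne0}r_j(n)\,g_s(n+j),\qquad \ord r_j(n)\ge\max(0,-j)\,n-C,
\]
with finitely many $j$ and a constant $C\geq0$. The function $u(n)=\ord g_s(n)-(C+1)n$ tends to infinity and is finite infinitely often. So $h(n)=\min_{k\ge n}u(k)$ is finite. Let $k\geq n$ attain the minimum. For some $j$ in the sum,
\[
u(k)\ge\max(0,-j)\,k-C+(C+1)j+u(k+j).
\]
A positive $j$ would contradict the choice of $k$. So $j=-i<0$. In particular $j_0$ is not the lowest index in $P_s$, which means that $P_s$ has a positive slope. Moreover
\[
h(n)\ge h(n-i)+in-C'
\]
for a constant $C'$. Since $(n-i)^2/2+in\ge n^2/2$, induction gives $h(n)\ge n^2/2-C''n$ for a large enough $C''$. Thus $g_{s+1}$ is moderate.

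\emph{Step 3.} If $s$ is smaller than every slope, the recurrence expresses $g_s(n)$, for large $n$, through earlier values with coefficients of nonnegative order. So $g_s$ is moderate. Increase $s$ as long as $g_s$ is negligible. By Step 2 we reach an $s$ for which $g_s$ is moderate and not negligible, and Step 1 applies.
\end{proof}

The expansion \eqref{expansion} may vanish identically on some residue classes. We deal with these classes by induction.

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{skein} it suffices to treat multisums. Call a progression $Dn+\rho$ \emph{good} for $F$ if $F$ is eventually zero on it, or if for every $J$
\begin{equation}\label{good}
t^{-\delta(n)}F(Dn+\rho)=\sum_{0\le j<J}\phi_j(n)\,t^{jn}+O(t^{Jn}).
\end{equation}
Here $t$ is a root of $q$, $\delta$ is an integer-valued polynomial of degree at most two, $\phi_j\in\CC((t))[n]$, and $\phi_0\ne0$. Subprogressions of a good progression are good.

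We claim that, for every multisum, $\N$ is a finite union of good progressions. Let $\mathbb K$ be the field of complex Puiseux series in $q$. The germs at infinity of $\mathbb K$-valued sequences form a vector space over $\mathbb K(x)$. Let $d$ be the dimension of the span of $F,yF,y^2F,\dots$, that is, the least order of a recurrence for $F$. We use induction on $d$. If $d=0$, then $F$ is eventually zero.

If $d>0$, Theorem \ref{qu} and Proposition \ref{expand} give an expansion \eqref{expansion} of $g_s$. A class modulo $D$ on which some $\psi_a$ is nonzero is good. Let $\rho$ be any other class, so that $g_s$ is negligible on it. Suppose that
\[
F,\ y^DF,\ \dots,\ y^{(d-1)D}F
\]
were independent. Then each $y^jF$ would be a combination of them over $\mathbb K(x)$. Nonzero rational functions of $q^n$ have order $O(n)$, and so do the ratios of shifts of $t^{sn(n-1)/2}$. So $g_s$ would be negligible on every class $\rho+j$, which is false. Hence these $d$ germs are dependent. Restricting the relation to the class $\rho$ gives a recurrence of order less than $d$ for the multisum $F(Dn+\rho)$. The claim follows by induction.

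Pass to a common modulus and a common root $t=q^{1/r}$. In \eqref{good} the order of $\phi_0(n)$ is constant for large $n$, and we may absorb it into $\delta$. The left side is then $\widehat F(Dn+\rho)$ for large $n$. After multiplying the modulus by $r$, the expansion takes the form
\[
\widehat F(Dn+\rho)=\sum_{j<J}\phi_j(n)\,q^{jn}+O(q^{Jn}),\qquad\phi_j\in\CC((t))[n].
\]
It remains to prove integrality. Suppose that $\phi_0,\dots,\phi_{j-1}$ take values in $\Z((q))$. For large $n$, a given coefficient of $\phi_j(n)$ equals the same coefficient of
\[
q^{-jn}\Big(\widehat F(Dn+\rho)-\sum_{i<j}\phi_i(n)q^{in}\Big)\in\Z((q)).
\]
So it is the zero polynomial if it belongs to a fractional power of $q$. Otherwise it is a polynomial with integer values at all large integers, hence at all integers. Thus $\phi_j\in\Q((q))[n]$ takes values in $\Z((q))$.
\end{proof}

\section{Computing the tails of inadequate networks}\label{s5}

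Write $T_\Gamma$ for the tail of a network $\Gamma$ on a given residue class. Since this now always exists, the relations of \cite{Ha} need no hypothesis on the rest of the network.

\begin{corollary}
The following hold for arbitrary networks with colors linear in $n$, on every class modulo a suitable $D$.
\begin{enumerate}
\item Let $\Gamma'$ be obtained from $\Gamma$ by replacing a vertex $(n,n,2n)$ by the chain of $b$ bubbles of \cite[Section 4]{Ha}. Then $T_{\Gamma'}=\pm\Psi(q^{b+1},q)\,T_\Gamma$ if $b$ is even, and $T_{\Gamma'}=\pm f(-q^{b+1},-q)\,T_\Gamma$ if $b$ is odd.
\item Let $\Gamma$ be the connected sum of $\Gamma_1$ and $\Gamma_2$ at vertices $(2n,2n,2n)$. Then $T_\Gamma=\pm T_{\Gamma_1}T_{\Gamma_2}/(q^2;q)_\infty$.
\end{enumerate}
\end{corollary}

\begin{proof}
The skein space of a vertex is one dimensional. So in (1) the two evaluations differ by a scalar that does not depend on $\Gamma$. By \cite[Sections 4 and 6]{Ha}, its first $n$ coefficients agree up to sign with the stated series. In (2) the evaluation is $\langle\Gamma_1\rangle\langle\Gamma_2\rangle/\Theta(2n,2n,2n)$, and the denominator has tail $\pm(q^2;q)_\infty$ by \eqref{theta}. Apply Theorem \ref{main} and compare coefficients.
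\end{proof}

A single tail need not exist, even for planar networks colored by $n$ and $2n$. For $k\ge2$, let $\Gamma_k$ be the prism made of two concentric $(k+2)$-gons joined by $k+2$ rungs. In one sector color the outer edge $2n$ and the inner edge $n$, and color the two rungs bounding this sector $n$. In all other sectors color the outer edge $n$ and the inner edge $2n$. Color the remaining $k$ rungs $2n$.

\begin{proposition}\label{prism}
Let $\epsilon=(-1)^k$ and $0\le a<k$, with $a\ne0$ if $k$ is odd. For $n+1\equiv a\pmod k$,
\[
T_{\Gamma_k}=\pm\frac{f(\epsilon q^{k-a},\epsilon q^{a})}{1-q}.
\]
\end{proposition}

\begin{proof}
Fuse the inner and outer edge of each sector. All fused edges must carry the same color $n+2i$, with $0\le i\le n$. Each rung contributes a tetrahedron divided by $\Theta(n,2n,n+2i)$. In \eqref{tet}, a rung colored $2n$ has vertex half-sums $2n+i,2n+i,2n,3n$ and cycle half-sums $3n+i,3n+i,3n$. For a rung colored $n$ they are $2n+i,2n+i,2n,2n$ and $3n+i,2n+i,3n$. Both sums have a single term, and we obtain
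\[
\langle\Gamma_k\rangle=\sum_{i=0}^n\Delta_{n+2i}
\left(\frac{(-1)^{n+i}[3n+1]!\,[n]!^3\,[n+i]!}{[2n]!^2\,[2n+i+1]!\,[n-i]!\,[i]!}\right)^{k}
\left(\frac{[n]!\,[n+i]!}{[2n]!\,[i]!}\right)^{2}.
\]
Up to terms independent of $i$, the orders of $\Delta_{n+2i}$ and of the two fractions are $-i$, $i(i+1)/2$ and $-ni/2$. Each fraction has equally many factorials above and below. So by \eqref{fact}, up to a sign and a power of $q$, the sum equals
\[
\frac1{1-q}\sum_{i=0}^n\epsilon^i\,q^{ki(i+1)/2-(n+1)i}\,U_{n,i},
\qquad U_{n,i}\in1+q^{\min(i,n-i)+1}\Z[[q]].
\]
Write $n+1=kl+a$ and $i=l+j$. The exponent becomes $kj(j+1)/2-aj$ plus a constant. Both $l$ and $n-l$ tend to infinity. So the normalized sum converges, up to sign, to $\sum_{j\in\Z}\epsilon^jq^{kj(j+1)/2-aj}$. This is the stated theta function, and its constant term is nonzero.
\end{proof}

\begin{remark}
The cube $\Gamma_2$ has tail $\pm\sum_{j\in\Z}q^{j^2}/(1-q)$ for even $n$ and $\pm\sum_{j\in\Z}q^{j^2+j}/(1-q)$ for odd $n$. It therefore has no tail in the sense of \cite{Ha}. For odd $k$ the numerators are the products
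\[
(q^a;q^k)_\infty(q^{k-a};q^k)_\infty(q^k;q^k)_\infty,\qquad 1\le a\le(k-1)/2.
\]
These are the theta functions of all the Andrews--Gordon identities of modulus $k$; the one in \cite{Ha} has $a=1$. They are distinct, so no single $D$ works for all planar networks colored by $n$ and $2n$.
\end{remark}

\section{Applications}\label{s6}

\subsection{The tails of the colored Jones polynomial}
Let $\mathfrak g$ be a complex simple Lie algebra and let $\lambda$ be a dominant weight. Let $J^{\mathfrak g}_{K,n\lambda}$ be the invariant of the zero-framed knot $K$ colored by the simple $U_v(\mathfrak g)$-module $V=V_{n\lambda}$, normalized to be $1$ on the unknot. With $q=v^2$ it lies in $\Z[q^{\pm1}]$ \cite{Le}, and it equals $1$ at $q=1$. Garoufalidis and L\^e \cite{GL1} proved $q$-holonomicity of these invariants by state sums. We need the more precise fact that they are multisums.

\begin{theorem}\label{jones}
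For all $K$, $\mathfrak g$ and $\lambda$, the sequence $J^{\mathfrak g}_{K,n\lambda}$ is a multisum. Hence its minimal recurrence is quasi-unipotent and it has a complete tail.
\end{theorem}

\begin{proof}
The second sentence follows from the first by Remark \ref{minimal} and Theorem \ref{main}. We use the notation of \cite{Lu}. A \emph{word} is a product of divided powers $E_i^{(a)}$ and $F_i^{(a)}$, followed on the right by the projection $1_\mu$ to a weight space. Call a sequence of operators on $V^{\otimes p}$ \emph{elementary} if it is a finite sum of sums \eqref{multisum} in which each term is multiplied by a tensor product of $p$ words. In each such sum the letters are fixed, while the exponents $a\geq0$ and the weights $\mu$ are integral affine functions of $(n,k)$.

Tensor products of elementary operators are elementary. So are compositions, since the product of two words is a word or zero according to a linear equation. The weights of $V$ are bounded linearly in $n$, and so are the exponents of the divided powers that act nontrivially on $V$ or $V\otimes V$. Every sum below can therefore be cut off by linear inequalities. In particular, an operator that acts on weight spaces by $v$ to a quadratic function of the weights is elementary.

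On a vector of weight $\mu$, with $h=\langle\mu,\alpha_i^\vee\rangle$, Lusztig's braid operators and their inverses are
\[
\sum_{a-b+c=h}(-1)^bv_i^{\pm(b-ac)}F_i^{(a)}E_i^{(b)}F_i^{(c)},\qquad
\sum_{a-b+c=-h}(-1)^bv_i^{\mp(b-ac)}E_i^{(a)}F_i^{(b)}E_i^{(c)}
\]
\cite[5.2]{Lu}. On a tensor product of weight spaces, $E_i^{(a)}$ acts by the sum of the $E_i^{(a')}\otimes E_i^{(a-a')}$, each multiplied by $v$ to a quadratic function of $a$, $a'$ and the weights. The same holds for $F_i^{(a)}$. So the braid operator $T_{w_0}$ of the longest Weyl group element and its inverse are elementary, both on $V$ and on $V\otimes V$. By Kirillov--Reshetikhin \cite{KR} and Levendorskii--Soibelman \cite{LS}, see also \cite{KT}, the $R$-matrix is
\[
\mathcal R=v^{(\mathrm{wt},\mathrm{wt})}\,(T_{w_0}^{-1}\otimes T_{w_0}^{-1})\,\Delta(T_{w_0}),
\]
where $\Delta(T_{w_0})$ is the action of $T_{w_0}$ on $V\otimes V$. Hence $\mathcal R^{\pm1}$ is elementary.

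Present $K$ as the closure of a braid on $p$ strands. The braid acts on $V^{\otimes p}$ by an elementary operator followed by a permutation of the factors, which is a $p$-cycle. The partial trace over $p-1$ factors of such a cycle composed with $A_1\otimes\dots\otimes A_p$ is the product of the $A_i$ in a fixed order. The pivotal element and the framing correction are elementary. Therefore $J^{\mathfrak g}_{K,n\lambda}\,\mathrm{id}_V$ is elementary.

In each word move all the letters $E$ to the right, using $E_iF_j=F_jE_i$ for $i\ne j$ and
\[
E_i^{(a)}F_i^{(b)}1_\mu=\sum_{c=0}^{\min(a,b)}
\genfrac{[}{]}{0pt}{}{a-b+h}{c}_{v_i}F_i^{(b-c)}E_i^{(a-c)}1_\mu
\]
\cite[23.1.3]{Lu}. The number of steps does not depend on $n$. The binomial coefficient with entries $l$ and $c$ is a term of the form in \eqref{multisum} if $l\ge c$. It vanishes if $0\le l<c$. If $l<0$, it is $(-1)^c$ times the one with entries $c-l-1$ and $c$. So splitting the range of summation keeps the expression elementary.

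Finally apply the operator to the highest weight vector and take the coefficient of that vector. A reordered word contributes $1$ if $\mu=n\lambda$ and all its exponents vanish, and $0$ otherwise. These are linear conditions, so the result is a multisum.
\end{proof}

\subsection{The stability conjecture}
Garoufalidis and Vuong call a sequence $F(n)$ \emph{$c$-stable} if there are Laurent series $\Phi_j(n,q)$ in $q$, whose coefficients are integer-valued quasi-polynomials in $n$, such that for every $k\geq0$
\begin{equation}\label{cstable}
\lim_{n\to\infty}q^{-k(n+1)}\Big(\widehat F(n)-\sum_{j\le k}\Phi_j(n,q)\,q^{j(n+1)}\Big)=0.
\end{equation}
They conjectured that $J^{\mathfrak g}_{K,n\lambda}$ is always $c$-stable \cite[Conjecture 1.5]{GV}. Theorem \ref{jones} proves \eqref{cstable} as it stands for $k=0$, and for all $k$ when $n+1$ is replaced by $\lfloor n/D\rfloor$. The replacement is needed.

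\begin{proposition}\label{counter}
Let $K'$ be the mirror image of the $(37,2)$-cable of the $(-2,3,7)$ pretzel knot $K$. The $\mathfrak{sl}_2$ colored Jones polynomial of $K'$ is not $c$-stable.
\end{proposition}

\begin{proof}
Write $J_{K,n}$ for the normalized invariant in the representation of dimension $n+1$. For every $n\geq0$ its highest power of $q$ is
\[
\max_{k\in\Z}\Big(\frac{9n^2+17n}2+kn-2k^2\Big)=\Big\lfloor\frac{37n^2}8+\frac{17n}2\Big\rfloor .
\]
See \cite[Section 1.1]{Ga2}, and \cite[Section 3.1]{GvdV} with $(m_1,m_2)=(2,1)$ for a proof. Put
\[
u_i=q^{37i(i+1)/2}\,[2i+1]\,J_{K,2i}(q^{-1}),\qquad S_n=\sum_{i=0}^n(-1)^iu_i .
\]
Then $u_0=1$, and the degree formula gives $\ord u_i=\lceil i/2\rceil$. So $S_n$ converges to a series $S_\infty$ with constant term $1$. The cabling formula \cite{Mo} reads
\[
[n+1]\,J_{K',n}=(-1)^nq^{-37n(n+2)/2}S_n,
\qquad\text{so}\qquad
\widehat J_{K',n}=(-1)^n\frac{1-q}{1-q^{n+1}}\,S_n .
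\]
Suppose that \eqref{cstable} holds. Quasi-polynomials that agree for large $n$ are equal, so the case $k=0$ forces $\Phi_0=(-1)^n(1-q)S_\infty$. The case $k=1$ then gives $S_n-S_\infty=O(q^n)$. Hence $u_n=\pm(S_n-S_{n-1})=O(q^n)$, which contradicts $\ord u_n=\lceil n/2\rceil$.
\end{proof}

\end{document}
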